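\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Open Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bo}{\partial\Omega}
\newcommand{\bos}{\partial^{*}\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rem}{\medskip\noindent\textbf{Remark:\ }}

\begin{document}

\title[Uniqueness of bounded $p$-harmonic extensions]
{A Harnack inequality for differences and the uniqueness of bounded $p$-harmonic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a bounded $p$-harmonic function in an unbounded domain is determined by its boundary values when nothing is prescribed at infinity. Our main result gives a positive answer in $\R^3$, for every $1<p<\infty$, every bounded continuous boundary function and every domain with unbounded boundary and uniformly $p$-fat complement. This includes the half-space. The answer is also positive in $\R^4$ and $\R^5$ for $p\geq2$, and in every $\R^n$ when $p>n-1$ or $p$ is close to $2$. The proof rests on a result which holds for all $n$ and $p$: if $u$ and $v$ are $p$-harmonic, then $v-\tau u$ satisfies a Harnack inequality and the strong maximum principle for every $\tau$ outside a set of Hausdorff dimension zero. We also show that a countable set of non-isolated boundary points can be ignored when two bounded $p$-harmonic functions are compared.
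\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$ and $1<p<\infty$. A continuous function $u\in W^{1,p}_{\rm loc}(\Omega)$ is \emph{$p$-harmonic} in a domain $\Omega\subset\R^n$ if
\[
\Delta_pu:=\dv(|\nabla u|^{p-2}\nabla u)=0
\]
in the sense of distributions. Given a bounded continuous function $f$ on $\bo$, the Dirichlet problem asks for a bounded function $u$ with
\begin{equation}\label{eq:D}
\Delta_pu=0\ \text{ in }\Omega,\qquad \lim_{x\to z}u(x)=f(z)\ \text{ for all }z\in\bo .
\end{equation}
In a bounded domain there is at most one solution, by the comparison principle. In an unbounded domain, \eqref{eq:D} says nothing about the point at infinity. For $p<n$ this point has positive capacity, and it can matter.

\begin{ex}
Let $p<n$, $\Omega=\{|x|>1\}$ and $f=0$. Both $0$ and $1-|x|^{(p-n)/(p-1)}$ are bounded solutions of \eqref{eq:D}.
\end{ex}

One expects uniqueness when the complement of $\Omega$ is thick at large scales. For $p=2$ this follows by applying the Phragm\'en--Lindel\"of theorem to the difference of two solutions. For $p\neq2$ the difference solves a linear equation whose ellipticity is not controlled. To our knowledge the following problem has been open even for the half-space of $\R^3$.

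\begin{question}\label{q:unique}
Let $\Omega$ be a half-space or, more generally, a domain with unbounded boundary and uniformly $p$-fat complement. Is the bounded solution of \eqref{eq:D} unique for every bounded continuous $f$?
\end{question}

The known results need more information at infinity. Periodic data on flat boundaries are treated by Wolff \cite{Wolff} and Akman--Lewis--Vogel \cite{ALV}. Hansevi \cite{Hansevi} considers $p$-parabolic sets, for which infinity has capacity zero. Bj\"orn--Bj\"orn--Li \cite{BBL} regard infinity as a boundary point and prove uniqueness for data which are continuous there or belong to a Sobolev class. Recently Korte--Rogovin--Shanmugalingam--Takala \cite{KRST} proved uniqueness in a class of uniform domains with unbounded boundary, also when infinity has positive capacity. Their theorem concerns Besov data and solutions of finite energy. A bounded solution of \eqref{eq:D} in general has infinite energy and no limit at infinity.

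A natural approach is to show that the difference of two solutions decreases by a definite amount from one scale to the next smaller one. This runs into a well-known problem, that of the \emph{strong comparison principle}.

\begin{question}\label{q:scp}
If $u\leq v$ are $p$-harmonic in a domain and agree at one point, is $u\equiv v$?
\end{question}

\noindent The answer is yes in the plane, by Manfredi \cite{Manfredi}. In any dimension $u=v$ near a contact point at which the gradient does not vanish; see Damascelli \cite{Damascelli}. For $n\geq3$ and $p\neq2$ the problem is open; see \cite{Lindqvist} and, for its present status, \cite{LW}.

We avoid this obstacle by replacing $u$ with a nearby multiple $\tau u$. Theorem \ref{thm:harnack} gives a Harnack inequality for differences, in which the constant is controlled on average over $\tau$. By Corollary \ref{cor:scp}, the strong comparison principle holds for $\tau u+\text{const}$ and $v$ for all $\tau$ outside a set of Hausdorff dimension zero. These two results hold for all $n$ and $p$, with no assumption on critical points. They do not decide the single value $\tau=1$, so Open Problem \ref{q:scp} remains open. They suffice for bounded solutions, because the error $|\tau-1|\sup|u|$ is paid only once, while a typical $\tau$ gives a gain at infinitely many scales.

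The main result is Theorem \ref{thm:main}. With Corollary \ref{cor:dirichlet}, it answers Open Problem \ref{q:unique} affirmatively whenever
\begin{equation}\label{eq:range}
p>n-1\qquad\text{or}\qquad (n-1)(n+1-p)\,|p-2|<n\max\{p,2\}.
\end{equation}
This condition holds for \emph{all} $1<p<\infty$ when $n\leq3$, so the problem is completely solved in these dimensions. It also holds for all $p\geq2$ when $n\leq5$. We do not settle the pairs $(n,p)$ outside \eqref{eq:range}.

Theorem \ref{thm:main} also allows countably many finite exceptional boundary points. For $p>n$, Bj\"orn \cite{Bjorn} showed that a continuous boundary function can be altered at countably many exterior ray points without changing the solution, and he treated jump discontinuities in the plane. Kim \cite{Kim} extended the first of these results to all non-isolated boundary points. Our theorem needs no continuity or one-sided limits at the exceptional points.

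The paper is organized as follows. Section 2 collects the known results that we use. Section 3 contains the Harnack inequality for differences. In Section 4 we prove a decay estimate in an annulus which meets the boundary. The uniqueness theorems and a locality theorem are deduced in Section 5, and Section 6 lists some open problems.

\section{Definitions and preliminary results}

Our general references are \cite{HKM} and \cite{Lindqvist}. We write $tB=B(x,tr)$ if $B=B(x,r)$, and $|E|$ for Lebesgue measure. For a domain $\Omega\neq\R^n$ we put $d(x)=\operatorname{dist}(x,\R^n\setminus\Omega)$. The boundary $\bo$ is taken in $\R^n$, and $\bos$ is the boundary in $\R^n\cup\{\infty\}$. Limits at boundary points are taken from within $\Omega$.

\begin{thm}{\rm(Comparison principle)}
Let $u,v$ be $p$-harmonic in an open set $D$. If $\limsup_{x\to z}(u-v)(x)\leq0$ for every $z\in\partial^*D$, then $u\leq v$ in $D$.
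\end{thm}

This form follows from the usual one, since $\{u-v>\ep\}$ is compactly contained in $D$ for each $\ep>0$. We also use that the Dirichlet problem in a ball is solvable for all continuous data.

\begin{thm}{\rm(Regularity \cite{DiB,Lewis83})}\label{thm:reg}
There are $C$ and $\gamma_0>0$, depending only on $n$ and $p$, such that the following hold for every $p$-harmonic function $u$ in $2B$, where $B=B(x,r)$.
\begin{itemize}
\item[i)] $\sup_B|\nabla u|+r^{\gamma_0}[\nabla u]_{C^{\gamma_0}(B)}\leq Cr^{-1}\sup_{2B}|u|$.
\item[ii)] $u$ is smooth in $\{\nabla u\neq0\}$.
\item[iii)] If $u\geq0$, then $|\nabla u(x)|\leq Cu(x)/r$.
\end{itemize}
\end{thm}

Here iii) follows from i) and the Harnack inequality. For linear equations $\dv(a\nabla\phi)=0$ with bounded and uniformly elliptic $a$, we use the estimate
\begin{equation}\label{eq:locbdd}
\sup_{B}\phi^2\leq \frac{C}{|B|}\int_{2B}\phi^2\,dx
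\end{equation}
for nonnegative subsolutions in $4B$. We also use the interior $C^{1,\gamma_0}$ estimate for solutions when $a\in C^{\gamma_0}$. See \cite[Theorems 8.17 and 8.32]{GT}.

\begin{defi}
A nonempty closed set $K\subset\R^n$ is \emph{uniformly $p$-fat} if there is $c_0>0$ such that
\[
\operatorname{cap}_p\big(K\cap\overline{B(z,r)},B(z,2r)\big)\geq c_0r^{n-p}\qquad\text{for all }z\in K,\ r>0,
\]
where $\operatorname{cap}_p$ is the variational capacity.
\end{defi}

The complement of a convex domain $\Omega\neq\R^n$, or of a domain above a Lipschitz graph, is uniformly $p$-fat for every $p$. If $p>n-1$, so is every nonempty closed set whose components are unbounded. If $p>n$, so is every nonempty closed set.

\begin{thm}\label{thm:fat}
Let $\R^n\setminus\Omega$ be uniformly $p$-fat. Then the following hold with $C=C(n,p,c_0)$.
\begin{itemize}
\item[i)] {\rm(Hardy's inequality \cite{Lewis88})} If $\phi$ is Lipschitz with compact support in $\Omega$, then $\int|\phi|^pd^{-p}\,dx\leq C\int|\nabla\phi|^p\,dx$.
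\item[ii)] {\rm(Maz'ya's inequality \cite[Chapter 10]{Mazya})} If $z\notin\Omega$, and $\phi$ is Lipschitz in $B(z,2r)$ and vanishes outside $\Omega$, then $\int_{B(z,2r)}|\phi|^p\,dx\leq Cr^p\int_{B(z,2r)}|\nabla\phi|^p\,dx$.
\item[iii)] {\rm(\cite[Chapters 6 and 9]{HKM})} The upper and lower Perron solutions of a bounded function $f$ on $\bos$ are bounded and $p$-harmonic. They tend to $f(z)$ at every $z\in\bo$ at which $f$ is continuous.
\end{itemize}
\end{thm}

Finally, we record the Caccioppoli inequalities for a difference.

\begin{lem}\label{lem:cacc}
Let $D$ be open and let $U,V$ be $p$-harmonic in $\Omega\cap D$. Extend $f=(U-V)_+$ by zero to $D$, and suppose that its support in $D$ lies in $\Omega$. Put $\lambda=(|\nabla U|+|\nabla V|)^{p-2}$, and let $\eta\geq0$ be Lipschitz with compact support in $D$. Then, with $C=C(p)$,
\begin{align}
\int f^k|\nabla f|^p\eta^2\,dx&\leq C\int\lambda f^{k+2}|\nabla\eta|^2\,dx&&\text{if }p\geq2,\ k\geq0,\label{eq:c1}\\
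\int\lambda|\nabla f|^2\eta^p\,dx&\leq C\int f^p|\nabla\eta|^p\,dx&&\text{if }p<2.\label{eq:c2}
\end{align}
Products of $\lambda$ with $|\nabla f|$ are taken to be zero where $\nabla f=0$.
\end{lem}

\begin{proof}
The field $J=|\nabla U|^{p-2}\nabla U-|\nabla V|^{p-2}\nabla V$ is divergence free. On $\{f>0\}$ it satisfies $J\cdot\nabla f\geq c\lambda|\nabla f|^2$ and $|J|\leq C\lambda|\nabla f|$. For $p\geq2$, test with $f^{k+1}\eta^2$, apply the Cauchy--Schwarz inequality, and use $\lambda\geq|\nabla f|^{p-2}$. For $p<2$, test with $f\eta^p$ and apply Young's inequality, noting that $(\lambda|\nabla f|)^{p/(p-1)}\leq\lambda|\nabla f|^2$.
\end{proof}

\section{The linearized equation and a Harnack inequality for differences}

In this section $n\geq2$ and $1<p<\infty$ are arbitrary. Let $u$ be $p$-harmonic. On the open set $R=\{\nabla u\neq0\}$ define
\[
G=|\nabla u|,\quad \nu=\frac{\nabla u}{G},\quad a=I+(p-2)\,\nu\otimes\nu,\quad L\phi=\dv(G^{p-2}a\nabla\phi).
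\]
The operator $L$ is the linearization of $\Delta_p$ at $u$. It annihilates the constants, $u$ itself, and the derivatives $\partial_ku$. The eigenvalues of $a$ are $1$ and $p-1$, so only the weight $G^{p-2}$ can degenerate.

The first lemma removes this weight. It is a Bochner-type computation, as in the gradient estimates of Cheng--Yau \cite{CY} and Kotschwar--Ni \cite{KN}, but the denominator is an arbitrary positive solution of the linearized equation.

\begin{lem}\label{lem:bochner}
There are $m,c>0$, depending only on $n$ and $p$, with the following property. If $\omega>0$ is smooth and $L\omega=0$ in $R$, then $g=G/\omega$ satisfies
\[
\dv(a\nabla g^m)\geq c\,g^m|\nabla\log\omega|^2\qquad\text{in }R.
\]
\end{lem}

\begin{proof}
Write $\langle\xi,\zeta\rangle=a\xi\cdot\zeta$ and $\|\xi\|^2=\langle\xi,\xi\rangle$. Put
\[
X=\nabla\log G,\quad Y=\nabla\log\omega,\quad Z=X-Y=\nabla\log g,\quad S=\sum_k\|\nabla\nu_k\|^2 .
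\]
Since $L\partial_ku=0$, $\partial_ku=G\nu_k$ and $\sum_k\nu_k\nabla\nu_k=0$, we have
\[
G\,LG+G^{p-2}\|\nabla G\|^2=L(G^2/2)=G^{p-2}\sum_k\|\nabla\partial_ku\|^2=G^{p-2}\|\nabla G\|^2+G^pS.
\]
Thus $LG=G^{p-1}S$. Every positive smooth $\phi$ satisfies
\[
\dv(a\nabla\log\phi)=G^{2-p}\frac{L\phi}{\phi}-\|\nabla\log\phi\|^2-(p-2)\langle X,\nabla\log\phi\rangle .
\]
Take $\phi=G$ and $\phi=\omega$, subtract, and insert $Y=X-Z$. This gives
\begin{equation}\label{eq:Z}
\begin{split}
\dv(aZ)&=S-(p-1)\|X\|^2+\|Y\|^2+(p-2)\langle X,Y\rangle\\
&=S-p\langle X,Z\rangle+\|Z\|^2 .
\end{split}
\end{equation}

The symmetry of the Hessian gives $\nabla G=(\nu\cdot\nabla)(G\nu)$. The equation $\dv(G^{p-1}\nu)=0$ gives $(p-1)\,\nu\cdot\nabla G=-G\dv\nu$. Hence
\[
X=(\nu\cdot\nabla)\nu-\frac{\dv\nu}{p-1}\,\nu ,
\]
and so $S\geq\kappa\|X\|^2$ for some $\kappa=\kappa(n,p)>0$. Let $m=p^2/(2\kappa)$. Then $p\langle X,Z\rangle\leq\frac\kappa2\|X\|^2+m\|Z\|^2$, and \eqref{eq:Z} yields
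\[
\dv(a\nabla g^m)=mg^m\big(\dv(aZ)+m\|Z\|^2\big)\geq mg^m\Big(\frac\kappa2\|X\|^2+\|Z\|^2\Big)\geq c\,g^m|Y|^2 .\qedhere
\]
\end{proof}

It follows that $|\nabla u|/\omega$ can be large at one point only if $|\nabla u|/|\nabla\omega|$ is large on a set of definite measure.

\begin{lem}\label{lem:linear}
Let $u$ be $p$-harmonic in $B(0,8)$, let $\omega\geq0$ be a smooth solution of $L\omega=0$ in $R$, and let $\theta>0$. If
\[
J:=\int_{R\cap B(0,4)}\Big(\frac{|\nabla u|}{|\nabla\omega|}\Big)^{\theta}dx<\infty ,
\]
then $|\nabla u|\leq CJ^{1/\theta}\omega$ in $R\cap B(0,2)$, where $C=C(n,p,\theta)$.
\end{lem}

\begin{proof}
Adding a constant to $\omega$ does not change $J$. We may therefore assume that $\omega\geq\ep>0$ and let $\ep\to0$ at the end. Put $g=G/\omega$ in $R$, and put $g=0$ and $a=I$ outside $R$. Since $g\leq|\nabla u|/\ep$, the function $g$ is continuous in $B(0,8)$.

Let $K=1+n/\theta$, and let $x_0$ maximize $(4-|x|)^Kg(x)$ over $\overline{B(0,4)}$. We may assume that the maximum is positive. Put $\rho=(4-|x_0|)/2$. Then $g\leq2^Kg(x_0)$ in $B(x_0,\rho)$. Consider
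\[
\Psi=\Big(\frac{g^m}{g(x_0)^m}-\frac12\Big)_+ .
\]
Its support in $B(0,8)$ lies in $R$. Hence $\Psi$ is locally Lipschitz and, by Lemma \ref{lem:bochner}, $\dv(a\nabla\Psi)\geq0$ weakly in $B(0,8)$. We have $\Psi(x_0)=1/2$ and $\Psi\leq2^{Km}$ in $B(x_0,\rho)$. By \eqref{eq:locbdd} there is $c>0$ such that
\[
D=B(x_0,\rho/2)\cap\{\Psi\geq c\}\qquad\text{satisfies}\qquad|D|\geq c\rho^n .
\]

Take $\eta\in C_0^\infty(B(x_0,\rho))$ with $\eta=1$ in $B(x_0,\rho/2)$ and $|\nabla\eta|\leq4/\rho$. Multiply the inequality of Lemma \ref{lem:bochner} by $\Psi\eta^2/g(x_0)^m$ and integrate. We obtain
\[
c\int\Psi^2\eta^2|\nabla\log\omega|^2\,dx\leq-\int a\nabla\Psi\cdot\nabla(\Psi\eta^2)\,dx\leq C\int\Psi^2|\nabla\eta|^2\,dx\leq C\rho^{n-2}.
\]
Therefore $|\nabla\log\omega|\leq C/\rho$ on at least half of $D$. On that half $g\geq2^{-1/m}g(x_0)$, and so
\[
\frac{|\nabla u|}{|\nabla\omega|}=\frac{g}{|\nabla\log\omega|}\geq c\rho\,g(x_0).
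\]
Hence $J\geq c\rho^{n+\theta}g(x_0)^\theta=c\,(\rho^Kg(x_0))^\theta$. By the choice of $x_0$, we have $g\leq\rho^Kg(x_0)$ in $B(0,2)$.
\end{proof}

We now turn to two $p$-harmonic functions.

\begin{defi}
Let $B$ be a ball of radius $r$. Let $u,v$ be $p$-harmonic in $8B$ and continuous in its closure. For $\tau\in[\frac12,2]$ put $M_B(\tau)=\max_{\overline{8B}}(\tau u-v)$. We denote by $\Lambda_B(\tau)$ the least $\Lambda\geq0$ such that
\[
r\,(|\nabla u|+|\nabla v|)\leq\Lambda\,\big(v-\tau u+M_B(\tau)\big)\qquad\text{in }B,
\]
and we put $\Lambda_B(\tau)=\infty$ if there is no such $\Lambda$.
\end{defi}

The sets $\{\Lambda_B\leq t\}$ are closed, so $\Lambda_B$ is a Borel function. Suppose that $\Lambda_B(\tau)<\infty$ and that $W=v-\tau u+M$ is nonnegative in $8B$, where $M$ is a constant. Then $M\geq M_B(\tau)$, so $r|\nabla W|\leq2\Lambda_B(\tau)W$ in $B$. Integration along segments gives the Harnack inequality
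\begin{equation}\label{eq:harnack}
\sup_BW\leq e^{4\Lambda_B(\tau)}\inf_BW .
\end{equation}

The next theorem is the basis of the paper. We linearize along a family of solutions, as Lewis--Nystr\"om do in \cite{LN}, and compare solutions at nearby points, as Caffarelli does in \cite{Caffarelli}. The averaging over $\tau$ is of the kind used by Kaufman \cite{Kaufman} for projections. Hara \cite{Hara} also uses several multiples of one solution to control both gradients, in energy estimates for quotients.

\begin{thm}\label{thm:harnack}
Let $0<\theta<\gamma\leq1$. Let $\mu$ be a Borel measure on $[\frac12,2]$ such that $\mu(I)\leq|I|^\gamma$ for every interval $I$. Then, for all $B$, $u$ and $v$ as above,
\[
\int\Lambda_B(\tau)^\theta\,d\mu(\tau)\leq C(n,p,\theta,\gamma).
\]
In particular, $\int_{1/2}^2\Lambda_B^\theta\,d\tau\leq C(n,p,\theta)$ for $0<\theta<1$.
\end{thm}

\begin{proof}
By scaling we may take $B=B(0,1)$.

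\emph{Step 1: a family of solutions.} For $0\leq\alpha\leq1$, let $u_\alpha$ be the $p$-harmonic function in $8B$ with boundary values $(1-\alpha)u+\alpha v$. Let $R_\alpha=\{\nabla u_\alpha\neq0\}$, and let $L_\alpha$ be the linearized operator at $u_\alpha$. By the comparison principle,
\[
|u_\alpha-u_\beta|\leq|\alpha-\beta|\max|v-u| .
\]
By Theorem \ref{thm:reg} and the Arzel\`a--Ascoli theorem, $\nabla u_\alpha(x)$ is jointly continuous in $[0,1]\times8B$. Let $N$ be the set of $\alpha\in(0,1)$ at which $\alpha\mapsto u_\alpha(x)$ is differentiable for every rational point $x\in8B$. It is a Borel set of full measure.

Fix $\alpha\in N$. The quotients $(u_\beta-u_\alpha)/(\beta-\alpha)$ are uniformly bounded. On each open set compactly contained in $R_\alpha$, and for $\beta$ near $\alpha$, they solve $\dv(A_\beta\nabla\phi)=0$, where
\[
A_\beta=\int_0^1D\mathcal A\big((1-t)\nabla u_\alpha+t\nabla u_\beta\big)\,dt,\qquad\mathcal A(\xi)=|\xi|^{p-2}\xi .
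\]
There the matrices $A_\beta$ are uniformly elliptic and uniformly H\"older continuous, and they converge uniformly to $D\mathcal A(\nabla u_\alpha)$ as $\beta\to\alpha$. So the quotients are precompact in $C^1_{\rm loc}(R_\alpha)$. Since they converge at the rational points, they converge in $C^1_{\rm loc}(R_\alpha)$. The limit $\psi_\alpha$ solves $L_\alpha\psi_\alpha=0$ and is therefore smooth. As a pointwise limit of continuous functions, $\nabla\psi_\alpha(x)$ is Borel in $(\alpha,x)$. None of these objects depends on $\tau$.

\emph{Step 2: a monotone family for each $\tau$.} Write $M=M_B(\tau)$, and put
\[
b=1-\alpha+\tau\alpha\in[\tfrac12,2],\qquad U_\alpha=\frac\tau b\,u_\alpha+\frac{\tau\alpha}b\,M .
\]
The function $U_\alpha$ is $p$-harmonic, with boundary values
\[
\tau u+\frac{\tau\alpha}b\,(v-\tau u+M).
\]
Since $\partial_\alpha(\tau\alpha/b)=\tau/b^2>0$, the comparison principle shows that $U_\alpha$ is nondecreasing in $\alpha$. Also $U_0=\tau u$ and $U_1=v+M$. For $\alpha\in N$ we have, in $R_\alpha$,
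\begin{equation}\label{eq:omega}
\partial_\alpha U_\alpha=\frac\tau{b^2}\,\omega_{\alpha,\tau},\qquad\text{where }\ \omega_{\alpha,\tau}=b\psi_\alpha+(1-\tau)u_\alpha+M .
\end{equation}
Thus $\omega_{\alpha,\tau}\geq0$ and $L_\alpha\omega_{\alpha,\tau}=0$.

\emph{Step 3: averaging over $\tau$.} Fix $\alpha\in N$ and $x\in R_\alpha$. At this point,
\[
\frac{|\nabla\omega_{\alpha,\tau}|}{|\nabla u_\alpha|}\geq b\,|\varphi(\tau)|,\qquad\text{where }\ \varphi(\tau)=\frac{\nabla\psi_\alpha\cdot\nabla u_\alpha}{|\nabla u_\alpha|^2}+\frac{1-\tau}{b}.
\]
We have $\varphi'(\tau)=-b^{-2}\leq-\frac14$. If $\tau_0$ minimizes $|\varphi|$ on $[\frac12,2]$, it follows that $b|\varphi(\tau)|\geq|\tau-\tau_0|/8$. Since $\theta<\gamma$, the integral $\int|\tau-\tau_0|^{-\theta}d\mu$ is bounded independently of $\tau_0$. Put
\[
J(\alpha,\tau)=\int_{R_\alpha\cap4B}\Big(\frac{|\nabla u_\alpha|}{|\nabla\omega_{\alpha,\tau}|}\Big)^\theta dx,\qquad J(\tau)=\int_NJ(\alpha,\tau)\,d\alpha .
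\]
Tonelli's theorem gives
\begin{equation}\label{eq:J}
\int J(\tau)\,d\mu(\tau)\leq C .
\end{equation}

\emph{Step 4: integration in $\alpha$.} Fix $\tau$ with $J(\tau)<\infty$. There is a set $N'\subset N$ with $|N'|=\frac12$ on which $J(\alpha,\tau)\leq2J(\tau)+1$. By Lemma \ref{lem:linear} and \eqref{eq:omega},
\begin{equation}\label{eq:speed}
|\nabla U_\alpha|\leq\Lambda\,\partial_\alpha U_\alpha\qquad\text{in }R_\alpha\cap2B,\ \text{ for }\alpha\in N',
\end{equation}
where $\Lambda=C(1+J(\tau))^{1/\theta}\geq1$. Let $x,y\in2B$ with $|x-y|\leq1/(2\Lambda)$. Put
\[
\xi(\alpha)=x+2\,|N'\cap[0,\alpha]|\,(y-x),\qquad h(\alpha)=U_\alpha(\xi(\alpha)).
\]
Then $|\xi'|\leq\chi_{N'}/\Lambda$ almost everywhere, and $h$ is Lipschitz. For almost every $\alpha$, as $t\downarrow0$,
\[
h(\alpha+t)-h(\alpha)=(U_{\alpha+t}-U_\alpha)(\xi(\alpha+t))+t\,\nabla U_\alpha(\xi(\alpha))\cdot\xi'(\alpha)+o(t).
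\]
The first term on the right is nonnegative. So $h'(\alpha)\geq0$ if $\xi'(\alpha)=0$ or $\xi(\alpha)\notin R_\alpha$. In the remaining case $\alpha\in N'$ and $\xi(\alpha)\in R_\alpha$. By Step 1 the first term then equals $t\,(\partial_\alpha U_\alpha)(\xi(\alpha))+o(t)$, and $h'(\alpha)\geq0$ by \eqref{eq:speed}. Hence $h(0)\leq h(1)$, that is,
\[
\tau u(x)\leq v(y)+M\qquad\text{for }x,y\in2B,\ |x-y|\leq1/(2\Lambda).
\]

Now fix $x\in B$. The two functions $v(x)+M-\tau u(\cdot)$ and $v(\cdot)+M-\tau u(x)$ are nonnegative and $p$-harmonic in $B(x,1/(2\Lambda))$. Both take the value $v(x)-\tau u(x)+M$ at $x$. Theorem \ref{thm:reg} iii) shows that $\Lambda_B(\tau)\leq C\Lambda$. The theorem now follows from \eqref{eq:J}.
\end{proof}

\rem For Lebesgue measure the range $\theta<1$ is sharp. If $u=v=x_1$, then $\Lambda_B(\tau)$ is a constant multiple of $|\tau-1|^{-1}$.

\begin{cor}\label{cor:scp}
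Let $u,v$ be $p$-harmonic in a domain $\Omega\subset\R^n$. There is a set $\mathcal E\subset\R$ of Hausdorff dimension zero such that, for $\tau\notin\mathcal E$, the function $v-\tau u$ is constant near each point where it has a local extremum. In particular, if $\tau\notin\mathcal E$, $c\in\R$ and $\tau u+c\leq v$ in $\Omega$, then either $\tau u+c<v$ in $\Omega$ or $\tau u+c\equiv v$.
\end{cor}

\begin{proof}
Let $\overline{8B}\subset\Omega$. If the Borel set $\{\Lambda_B=\infty\}$ had positive dimension, then by Frostman's lemma it would carry a nonzero measure $\mu$ as in Theorem \ref{thm:harnack}, for some $\gamma>0$. This is impossible. Take the union of these sets over all such balls with rational center and radius. It has dimension zero.

Let $\tau\in[\frac12,2]$ lie outside this union, and let $v-\tau u$ have a local minimum at $x$. Choose a small rational ball $B$ containing $x$. Then \eqref{eq:harnack} shows that $v-\tau u$ is constant in $B$. To cover maxima and all $\tau\neq0$, apply this to the pairs $(\pm2^ju,\pm v)$, $j\in\mathbb Z$. The last statement follows from the connectedness of $\Omega$.
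\end{proof}

\section{Decay of differences near the boundary}

Throughout this section $\R^n\setminus\Omega$ is uniformly $p$-fat and $0<\delta<\frac12$ is fixed. Unless stated otherwise, constants depend only on $n$, $p$, $c_0$ and $\delta$.

\begin{defi}
A pair $(u,v)$ is \emph{admissible} in an open set $D$ if $u$ and $v$ are $p$-harmonic in $\Omega\cap D$, $|u|\leq1$ and $|v|\leq1$ there, and
\[
\limsup_{x\to z}(u-v)(x)\leq0\qquad\text{for every }z\in\bo\cap D .
\]
\end{defi}

This definition contains no modulus of continuity at the boundary. Even so, the set where $u-v>\delta$ is uniformly thin near $\bo$.

\begin{lem}\label{lem:thin}
Let $z\in\bo$, and let $(u,v)$ be admissible in $B(z,4r)$. Then
\[
\int_{\Omega\cap B(z,r)\cap\{u-v>\delta\}}d^{-p}\,dx\leq Cr^{n-p}.
\]
\end{lem}

\begin{proof}
We may take $r=1$. By Theorem \ref{thm:reg}, $|\nabla u|+|\nabla v|\leq C/d$ in $\Omega\cap B(z,2)$. Let $f=(u-v-\delta/2)_+$, so that $f\leq2$. Take $\eta\in C_0^\infty(B(z,2))$ with $0\leq\eta\leq1$, $|\nabla\eta|\leq2$ and $\eta=1$ in $B(z,1)$. Then $f\eta$ has compact support in $\Omega$, so all integrals below are finite.

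Suppose that $p\geq2$. Put $F=f^{p+1}$ and $H=\int(F\eta/d)^p\,dx$. Apply \eqref{eq:c1} with $k=p^2$ and with $\eta^{p/2}$ in place of $\eta$. Since $\lambda\leq Cd^{2-p}$ and $f^{p^2+2}\leq CF^{p-2}$, we get
\[
\int|\nabla F|^p\eta^p\,dx\leq C\int_{\Omega\cap B(z,2)}\Big(\frac{F\eta}d\Big)^{p-2}dx\leq CH^{1-2/p}.
\]
Hardy's inequality for $F\eta$ now gives $H\leq CH^{1-2/p}+C$. Hence $H\leq C$.

Suppose that $p<2$. Then $\lambda\geq cd^{2-p}$, and \eqref{eq:c2} gives $\int d^{2-p}|\nabla f|^2\eta^p\,dx\leq C$. Put $H=\int f^2\eta^pd^{-p}\,dx$. By Hardy's inequality for $f^{2/p}\eta$ and H\"older's inequality,
\[
H\leq C+C\int f^{2-p}|\nabla f|^p\eta^p\,dx\leq C+CH^{1-p/2}\Big(\int d^{2-p}|\nabla f|^2\eta^p\,dx\Big)^{p/2}.
\]
Again $H\leq C$. In both cases the lemma follows, because $f>\delta/2$ where $u-v>\delta$.
\end{proof}

\begin{lem}\label{lem:porous}
There is $\sigma_1\in(0,\frac12)$ with the following property. Let $x\in\Omega$, $r=d(x)$, and let $z\in\bo$ with $|x-z|=r$. Let $V$ be the component of $B(z,2r)\cap\{d>\sigma_1r\}$ containing $x$. If $(u,v)$ is admissible in $B(z,8r)$, then $u-v\leq\delta$ at some point of $V$.
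\end{lem}

\begin{proof}
Suppose that $u-v>\delta$ in $V$. Define
\[
\phi=\min\Big\{1,\frac{\log(d/(\sigma_1r))}{\log(1/(2\sigma_1))}\Big\}\ \text{ in }V,\qquad\phi=0\ \text{ in }B(z,2r)\setminus V .
\]
Since $d=\sigma_1r$ on $\partial V\cap B(z,2r)$, the function $\phi$ is Lipschitz in $B(z,2r)$. It vanishes outside $\Omega$ and equals $1$ in $B(x,r/2)$. By Maz'ya's inequality and Lemma \ref{lem:thin},
\[
r^{n-p}\leq C\int_{B(z,2r)}|\nabla\phi|^p\,dx\leq\frac{C}{\log^p(1/(2\sigma_1))}\int_Vd^{-p}\,dx\leq\frac{Cr^{n-p}}{\log^p(1/(2\sigma_1))}.
\]
This is false when $\sigma_1$ is small.
\end{proof}

We can now prove the decay estimate at one scale. Put
\[
I=[1-\delta,1+\delta],\qquad w_\tau=\tau u-v,\qquad S_r=\{|x|=r\},\qquad A_r=\{r/2<|x|<2r\}.
\]
For an admissible pair and $\tau\in I$ we have $|w_\tau-w_1|\leq\delta$.

\begin{thm}\label{thm:decay}
Assume \eqref{eq:range}. There is $c_*>0$ with the following property. Suppose that $S_r$ meets $\bo$ and that $(u,v)$ is admissible in $A_r$. Put $M(\tau)=\sup_{\Omega\cap A_r}w_\tau$. Then there is a measurable set $I'\subset I$ with $|I'|\geq|I|/2$ such that
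\[
w_\tau\leq M(\tau)-c_*\ \text{ on }\Omega\cap S_r\qquad\text{whenever }\tau\in I'\text{ and }M(\tau)\geq4\delta .
\]
\end{thm}

\begin{proof}
We may take $r=1$. Write $A=A_1$, $A'=\{\frac78\leq|x|\leq\frac98\}$, and $W_\tau=M(\tau)-w_\tau\geq0$. Let $0<\sigma\leq\frac1{100}$ be a parameter, to be chosen at the end. The constants in Step 1 depend on $\sigma$. Those denoted by $C$ in the later steps do not.

\emph{Step 1: points away from the boundary.} We find $\ep=\ep(\sigma)\in(0,\delta]$ and $I_1\subset I$ with $|I\setminus I_1|\leq\delta/2$ such that
\begin{equation}\label{eq:deep}
W_\tau\geq\ep\ \text{ in }A'\cap\{d\geq\sigma\}\qquad\text{if }\tau\in I_1\text{ and }M(\tau)\geq4\delta .
\end{equation}
Let $K=\{\frac34\leq|x|\leq\frac54\}\cap\{d\geq\sigma_1\sigma\}$. Cover $K$ by at most $N=N(\sigma)$ balls $B$ of radius $\sigma_1\sigma/10$ centered in $K$. For each of them, $\overline{8B}\subset\Omega\cap A$. By Theorem \ref{thm:harnack} and Chebyshev's inequality, there are $t=t(\sigma)$ and $I_1$ with $|I\setminus I_1|\leq\delta/2$ such that $\Lambda_B\leq t$ on $I_1$ for all these balls. By \eqref{eq:harnack}, for $\tau\in I_1$,
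\[
W_\tau(x)\geq e^{-4tN}W_\tau(y)\qquad\text{if $x$ and $y$ lie in a connected subset of }K .
\]

Let $x\in A'$ with $d(x)\geq\sigma$. If $d(x)\leq\frac1{100}$, put $x'=x$. Otherwise follow a path in $A'$ from $x$ to a point of $\bo\cap S_1$, and let $x'$ be its first point with $d(x')=\frac1{100}$. Lemma \ref{lem:porous} applies at $x'$, and the set $V$ in that lemma lies in $K$. So a connected subset of $K$ joins $x$ to a point $y$ with $w_1(y)\leq\delta$. Then $W_\tau(y)\geq4\delta-2\delta$. This proves \eqref{eq:deep} with $\ep=\delta e^{-4tN}$.

\emph{Step 2: a covering independent of $\tau$ and $\sigma$.} Let
\[
T=\{x\in\Omega\cap A':\ d(x)\leq\tfrac1{100},\ w_1(x)>2\delta\}.
\]
By Theorem \ref{thm:reg} there is $\kappa\in(0,\frac1{100}]$ such that $w_1>\delta$ in $B(x,\kappa d(x))$ for every $x\in T$. By the Vitali covering lemma there are disjoint balls $B(x_i,r_i)$, with $x_i\in T$ and $r_i=\kappa d(x_i)$, such that the balls $B_i=B(x_i,5r_i)$ cover $T$. Note that $\overline{8B_i}\subset\Omega\cap A$.

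Take a maximal $\frac1{100}$-separated set of points $z\in\bo$ with $\operatorname{dist}(z,A')\leq\frac1{100}$. The number of these points is at most $C(n)$. The balls $B(z,\frac1{20})$ cover every $B(x_i,r_i)$, and $B(z,\frac15)\subset A$. Lemma \ref{lem:thin} therefore gives
\begin{equation}\label{eq:sum}
\sum_ir_i^{n-p}\leq C\sum_i\int_{B(x_i,r_i)}d^{-p}\,dx\leq C .
\end{equation}

From now on, let $\tau\in I_1$ and $M(\tau)\geq4\delta$. Put
\[
Z=\{x\in\Omega\cap A':W_\tau(x)<\ep\}.
\]
In $Z$ we have $w_\tau>3\delta$, and $d<\sigma$ by \eqref{eq:deep}. Hence $Z\subset T$. If $B_i$ meets $Z$, then $d(x_i)<2\sigma$. Thus
\begin{equation}\label{eq:cover}
Z\subset\bigcup_{r_i\leq\sigma}B_i .
\end{equation}

\emph{Step 3: the case $p>n-1$.} Suppose that $Z$ contains a point $x\in S_1$. Let $D$ be the component of $\{W_\tau<\ep\}\subset\Omega\cap A$ containing $x$. If $D\subset A'$, then $\overline D$ is a compact subset of $\Omega\cap A$, because $w_1>2\delta$ in $D$. Then $W_\tau=\ep$ on $\partial D$, which contradicts the comparison principle. So $Z$ contains a path from $S_1$ to $\partial A'$. By \eqref{eq:cover} and \eqref{eq:sum},
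\[
\frac18\leq10\sum_{r_i\leq\sigma}r_i\leq10\,\sigma^{p+1-n}\sum_ir_i^{n-p}\leq C\sigma^{p+1-n}.
\]
Choose $\sigma$ so small that this is false. The theorem then holds with $I'=I_1$ and $c_*=\ep$.

\emph{Step 4: an integral gradient bound when $p\leq n-1$.} Now $n\geq3$ and the second condition in \eqref{eq:range} holds. Put $P=\max\{p,2\}$. We can choose $s$ with
\begin{equation}\label{eq:s}
1<s<\frac n{n+1-p},\qquad(n-1)|p-2|<sP .
\end{equation}
Then $\theta=(n-p)s/(n-s)$ lies in $(0,1)$. For any $\tau\in I$ define
\[
g=\sup_i\,r_i^{-1}\Lambda_{B_i}(\tau)\chi_{B_i}.
\]
Since $\theta/s<1$,
\[
\Big(\int g^s\,dx\Big)^{\theta/s}\leq C\Big(\sum_i\Lambda_{B_i}(\tau)^sr_i^{n-s}\Big)^{\theta/s}\leq C\sum_i\Lambda_{B_i}(\tau)^\theta r_i^{n-p}.
\]
By Theorem \ref{thm:harnack} and \eqref{eq:sum}, the integral of the right-hand side over $I$ is at most $C$. So there is $I_2\subset I$ with $|I\setminus I_2|\leq\delta/2$ such that, for $\tau\in I_2$,
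\begin{equation}\label{eq:g}
\int g^s\,dx\leq C\qquad\text{and}\qquad|\nabla u|+|\nabla v|\leq g\,W_\tau\ \text{ in }T .
\end{equation}
We take $I'=I_1\cap I_2$.

\emph{Step 5: iteration when $p\leq n-1$.} We use De Giorgi's method, with cutoff functions adapted to good spheres as in Bella--Sch\"affner \cite{BS}. Fix $\tau\in I'$ with $M(\tau)\geq4\delta$, and fix $x\in\Omega\cap S_1$. Write $D_t=B(x,t)$, so that $D_{1/8}\subset A'$. For $0\leq k\leq\frac12$ let
\[
f_k=(1-k-W_\tau/\ep)_+ ,
\]
extended by zero outside $\Omega$. Then $0\leq f_k\leq1$, and $f_k=(U-V)_+$ with $U=\tau u/\ep$ and $V=(v+M(\tau))/\ep+k-1$. The set $D_{1/8}\cap\{f_k>0\}$ lies in $Z$. On it $|\nabla U|+|\nabla V|\leq2g$, by \eqref{eq:g}. Note that this bound does not involve $\ep$.

Define $q$ and $\beta$ by
\[
q=p\ \text{ if }p\geq2,\qquad\frac1q=\frac12+\frac{2-p}{2s}\ \text{ if }p<2,\qquad\beta=1-\frac{P-2}s .
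\]
Then $1<q\leq n-1$. In both cases the second inequality in \eqref{eq:s} says that $\frac\beta P>\frac1q-\frac1{n-1}$. In particular $\beta>0$. Choose a finite $q^*$ with
\begin{equation}\label{eq:qstar}
\frac\beta P>\frac1{q^*}>\frac1q-\frac1{n-1}.
\end{equation}

Let $\eta\geq0$ be Lipschitz, supported in $D_{1/8}$ and equal to $1$ in $D_\rho$. We claim that
\begin{equation}\label{eq:energy}
\|\nabla f_k\|_{L^q(D_\rho)}^P\leq C\int_{\{f_k>0\}}g^{P-2}\,|\nabla\eta|^{\min\{p,2\}}\,dy .
\end{equation}
For $p\geq2$ this follows from \eqref{eq:c1} with exponent zero. For $p<2$ we have $(2-p)q/(2-q)=s$, so H\"older's inequality gives
\[
\int_{D_\rho}|\nabla f_k|^q\,dy\leq\Big(\int_{D_\rho}\lambda|\nabla f_k|^2\,dy\Big)^{q/2}\Big(\int(2g)^s\,dy\Big)^{1-q/2}.
\]
Then \eqref{eq:energy} follows from \eqref{eq:c2} and \eqref{eq:g}.

Put $Q(k,\rho)=\|f_k\|_{W^{1,q}(D_\rho)}$. Let $0\leq h<k\leq\frac12$ and $\frac1{16}\leq\rho<\rho'\leq\frac3{32}$. Write $Q=Q(h,\rho')$ and $\ell=(k-h)(\rho'-\rho)$. By Chebyshev's inequality there is $\Sigma\subset(\rho,\rho')$ with $|\Sigma|\geq(\rho'-\rho)/2$ such that, for $t\in\Sigma$,
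\[
\|f_h\|_{W^{1,q}(\partial D_t)}^q\leq\frac{CQ^q}{\rho'-\rho},\qquad\int_{\partial D_t}g^s\,d\mathcal H^{n-1}\leq\frac C{\rho'-\rho}.
\]
We have $f_h>k-h$ where $f_k>0$. By \eqref{eq:qstar}, $W^{1,q}(\partial D_t)$ embeds in $L^{q^*}(\partial D_t)$, uniformly in $t$. So $\partial D_t\cap\{f_k>0\}$ has area at most $C(Q/\ell)^{q^*}$, and H\"older's inequality gives
\[
\int_{\partial D_t\cap\{f_k>0\}}g^{P-2}\,d\mathcal H^{n-1}\leq C\ell^{-1}(Q/\ell)^{\beta q^*}\qquad\text{for }t\in\Sigma .
\]
Use \eqref{eq:energy} with $\eta(y)=|\Sigma\cap(|y-x|,\infty)|/|\Sigma|$. Its gradient is at most $2/\ell$, and it vanishes almost everywhere on $\{|y-x|\notin\Sigma\}$. Thus
\[
\|\nabla f_k\|_{L^q(D_\rho)}^P\leq C\ell^{-3}(Q/\ell)^{\beta q^*}.
\]
The Sobolev inequality in $D_{\rho'}$ also gives
\[
\|f_k\|_{L^q(D_\rho)}\leq|D_{\rho'}\cap\{f_k>0\}|^{1/q}\leq C(Q/\ell)^{n/(n-q)} .
\]
Let $\chi=\min\{\beta q^*/P,\ n/(n-q)\}$. Then $\chi>1$ by \eqref{eq:qstar}, and
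\[
Q(k,\rho)\leq C\ell^{-C}Q(h,\rho')^\chi\qquad\text{if }Q(h,\rho')\leq1 .
\]
Take $k_j=(1-2^{-j})/2$, $\rho_j=\frac1{16}+2^{-j-5}$ and $Q_j=Q(k_j,\rho_j)$. We get $Q_{j+1}\leq C^{j+1}Q_j^\chi$ as long as $Q_j\leq1$. Hence there is $c_1>0$, independent of $\sigma$ and $\ep$, such that $Q_0\leq c_1$ implies $Q_j\to0$.

It remains to make $Q_0$ small. By \eqref{eq:cover} and \eqref{eq:sum},
\[
|Z|\leq C\sum_{r_i\leq\sigma}r_i^n\leq C\sigma^p .
\]
Apply \eqref{eq:energy} with $k=0$, $\rho=\frac3{32}$ and a standard cutoff function. With H\"older's inequality and \eqref{eq:g} it gives
\[
Q_0\leq C|Z|^{\beta/P}+|Z|^{1/q}.
\]
Choose $\sigma$ so small that the right-hand side is at most $c_1$. Then $f_{1/2}=0$ in $D_{1/16}$, and so $W_\tau(x)\geq\ep/2$. The theorem holds with $c_*=\ep/2$.
\end{proof}

\section{Main results on uniqueness and locality}

In this section we assume that $(n,p)$ satisfies \eqref{eq:range} and that $\Omega\subset\R^n$ is a domain, bounded or not, with uniformly $p$-fat complement. For $p>n$ this allows every domain $\Omega\neq\R^n$.

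We first treat one exceptional point. As in Kim \cite[Theorem 4.1]{Kim}, we use a sequence of annuli each containing a point of the complement, with a gain that does not depend on the annulus.

\begin{thm}\label{thm:point}
Let $x_0\in\bos$ be a non-isolated point of $\bos$, possibly $x_0=\infty$, and let $D$ be an open neighborhood of $x_0$. Let $u,v$ be bounded and $p$-harmonic in $\Omega\cap D$. If $\limsup_{x\to z}(u-v)(x)\leq0$ for every $z\in\bo\cap D$ with $z\neq x_0$, then
\[
\limsup_{x\to x_0}(u-v)(x)\leq0 .
\]
\end{thm}

\begin{proof}
We may assume that $|u|,|v|\leq1$ and that $x_0$ is $0$ or $\infty$. Limits in $r$ are taken as $r\to0$ or $r\to\infty$ accordingly. Suppose that $\limsup_{x\to x_0}(u-v)>5\delta$ for some $0<\delta<\frac12$. For $\tau\in I$ put
\[
m_\tau(r)=\max\Big\{\delta,\ \sup_{\Omega\cap S_r}w_\tau\Big\}.
\]
At the points of $\bo\cap D$ other than $x_0$ we have $\limsup w_\tau\leq\delta$. So the comparison principle in $\Omega\cap\{r'<|x|<r''\}$ gives
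\[
m_\tau(r)\leq\max\{m_\tau(r'),m_\tau(r'')\}\qquad\text{for }r'<r<r'',
\]
provided that the closed annulus lies in $D$. Taking $r'$ and $r''$ from a sequence which realizes the lower limit, we see that $m_\tau(r)$ has a limit. This limit is finite and larger than $4\delta$.

Since $x_0$ is not isolated, there are radii $r_j$, tending to $0$ or $\infty$, such that $S_{r_j}$ meets $\bo$ and $A_{r_j}\subset D$. Let $I_j'$ be the sets given by Theorem \ref{thm:decay}. Each has measure at least $|I|/2$, so some $\tau\in I$ belongs to infinitely many of them. For this $\tau$ and infinitely many $j$,
\[
\sup_{\Omega\cap S_{r_j}}w_\tau\leq\sup_{\Omega\cap A_{r_j}}w_\tau-c_* .
\]
Both suprema tend to $\lim m_\tau(r)$, which is a contradiction.
\end{proof}

\begin{thm}\label{thm:main}
Let $E\subset\bos$ be a countable set which contains no isolated point of $\bos$. Let $u,v$ be bounded and $p$-harmonic in $\Omega$. If
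\[
\limsup_{x\to z}(u-v)(x)\leq0\qquad\text{for every }z\in\bos\setminus E,
\]
then $u\leq v$ in $\Omega$.
\end{thm}

\begin{proof}
The function $h(z)=\limsup_{x\to z}(u-v)(x)$ is upper semicontinuous on the compact set $\bos$. By the comparison principle it suffices to show that $h\leq0$. Suppose that $\max h>0$. Since $h$ takes only countably many positive values, we can choose $t\in(0,\max h)$ which is not a value of $h$. The set $\{h\geq t\}\subset E$ is nonempty, compact and countable. It therefore contains a point $x_0$ which is isolated in this set. Theorem \ref{thm:point}, applied to $u-t$ and $v$ near $x_0$, gives $h(x_0)\leq t$. So $h(x_0)=t$, contrary to the choice of $t$.
\end{proof}

The case $E=\emptyset$ of the next corollary answers Open Problem \ref{q:unique} in the range \eqref{eq:range}.

\begin{cor}\label{cor:dirichlet}
Suppose that $\Omega$ is bounded or that $\bo$ is unbounded. Let $E\subset\bo$ be a countable set which contains no isolated point of $\bo$. Let $f$ be bounded on $\bo$ and continuous at each point of $\bo\setminus E$. Then there is exactly one bounded $p$-harmonic function in $\Omega$ which tends to $f(z)$ at every $z\in\bo\setminus E$. It equals both Perron solutions of $f$, whatever finite value is assigned at $\infty$.

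In particular, for every $1<p<\infty$, each bounded continuous function on $\R^2$ has exactly one bounded $p$-harmonic extension to the half-space $\R^3_+$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:fat} iii), both Perron solutions have the required limits. If $\bo$ is unbounded, then $\infty$ is not isolated in $\bos$. Uniqueness follows from Theorem \ref{thm:main}, with the exceptional set $E$ or $E\cup\{\infty\}$.
\end{proof}

\rem Finite isolated boundary points occur only when $p>n$, and they must be excluded. If $z$ is such a point, then $\chi_{\{z\}}$ is continuous on $\bos$. Its Perron solution is nonzero, although it vanishes on $\bo\setminus\{z\}$.
\medskip

The same argument shows that distant boundary values have little influence, uniformly over all bounded data.

\begin{thm}\label{thm:local}
For every $0<\ep<1$ there is $N=N(n,p,c_0,\ep)$ with the following property. Let $r_1,\dots,r_N$ be radii such that $r_{j+1}\geq2r_j$ and each $S_{r_j}$ meets $\bo$. If $(u,v)$ is admissible in $B(0,2r_N)$, then $u-v\leq\ep$ in $\Omega\cap B(0,r_1)$.
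\end{thm}

\begin{proof}
Take $\delta=\ep/5$, and let $I_1',\dots,I_N'$ be the sets given by Theorem \ref{thm:decay}. Some $\tau\in I$ lies in at least $N/2$ of them. The function $F(r)=\sup_{\Omega\cap B(0,r)}w_\tau$ is nondecreasing and at most $3$. If the conclusion fails, then $F(r_1)>4\delta$. The comparison principle then gives $F(r_j)\leq\sup_{\Omega\cap S_{r_j}}w_\tau$ for every $j$. Hence
\[
F(r_j)\leq F(2r_j)-c_*\qquad\text{whenever }\tau\in I_j' .
\]
Adding these inequalities gives $Nc_*/2\leq3$. It is enough to take $N>6/c_*$.
\end{proof}

\section{Open problems}

Condition \eqref{eq:range} enters only in Steps 3--5 of the proof of Theorem \ref{thm:decay}. There it rules out that $w_\tau$ stays near its maximum along a thin set running close to the boundary. We do not know whether the condition is needed.

\begin{question}
Is the bounded solution of \eqref{eq:D} in a half-space unique when $n\geq4$ and \eqref{eq:range} fails?
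\end{question}

For $p=2$, uniform fatness can be replaced by a Wiener condition at infinity.

\begin{question}
Let $p<n$, and suppose that the only bounded solution of \eqref{eq:D} with $f=0$ is zero. Does \eqref{eq:D} have at most one bounded solution for every bounded continuous $f$?
\end{question}

A positive answer to Open Problem \ref{q:scp} would mean that the set $\mathcal E$ in Corollary \ref{cor:scp} can be taken empty. The following is an intermediate question.

\begin{question}
Can $\mathcal E$ always be taken countable?
\end{question}

\end{document}
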